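\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[The critical dimension for stagnation]{Stable one-phase free boundaries with gravity: the critical dimension for stagnation is six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stagnation points of the degenerate one-phase problem $\Delta u=0$ in $\{u>0\}$, $|\nabla u|^2=x_n$ on $\partial\{u>0\}$. We prove that solutions which are stable, or have finite Morse index, have no stagnation points if $n\le5$, isolated ones if $n=6$, and a stagnation set of Hausdorff dimension at most $n-6$ in general. This is sharp: an explicit conical crest in $\R^6$ is stable. In particular, the stagnation set of a local minimizer of the Alt--Caffarelli functional with gravity has dimension at most $n-6$, where the known bound was $n-2$. We also show that in high dimensions absolute minimizers do have stagnation points.
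\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Alt and Caffarelli \cite{AC81} developed the regularity theory for non-negative minimizers of
\begin{equation}\label{e:functional}
J_Q(u,\Omega):=\int_\Omega|\nabla u|^2+Q^2\chi_{\{u>0\}}\,dx,\qquad \Omega\subset\R^n,\quad n\ge 2,
\end{equation}
for weights $Q$ bounded away from zero. For such weights, the size of the singular set of $\partial\{u>0\}$ is governed by the first dimension $k^*$ which admits a non-flat minimizing cone. It was shown in \cite{CJK04,JS15,DJ09} that $5\le k^*\le7$, and the recent preprint \cite{OAI26} proves $k^*=7$. This paper concerns the corresponding question for the degenerate weight which comes from gravity.

Write $x=(x',y)\in\R^{n-1}\times\R$ and $\Gamma=\{y=0\}$, and think of $y$ as depth. For $Q=\sqrt{y^+}$, critical points of \eqref{e:functional} solve
\begin{equation}\label{e:problem}
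\Delta u=0\ \text{ in }\{u>0\},\qquad |\nabla u|^2=y\ \text{ on }\partial\{u>0\}.
\end{equation}
Free boundary points on $\Gamma$ are called \emph{stagnation points}. For $n=2$, \eqref{e:problem} describes steady water waves, and the crest of the extreme Stokes wave is a stagnation point. For $n\ge3$ it is not the physical water wave problem, but the generalization studied by V\u{a}rv\u{a}ruc\u{a} and Weiss \cite{VW11}. Arama and Leoni \cite{AL12} and Gravina and Leoni \cite{GL18} studied minimizers with the aim of finding one whose free boundary reaches $\Gamma$. Their work led McCurdy \cite{Mc20} to ask how large $\partial\{u>0\}\cap\Gamma$ can be. We summarize what is known, and refer to the cited papers for the precise hypotheses.

\begin{theorem}\label{t:previous}
The following hold.
\begin{itemize}
\item[i.] (\cite{AFT82,Pl02,VW11}) If $n=2$, the only non-zero blow-up at a stagnation point is the $120^\circ$ Stokes corner.
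\item[ii.] (\cite{VW11}) The stagnation points with a non-zero blow-up form a set of dimension at most $n-2$.
\item[iii.] (\cite{Mc20}) For local minimizers with $Q=\dist(\cdot,\Gamma)^\gamma$, this set is $(n-2)$-rectifiable and has locally finite $(n-2)$-dimensional upper Minkowski content.
\item[iv.] (\cite{Mc21,MN22,DPY26}) There are no cusps, that is, stagnation points at which $\{u>0\}$ has density zero.
\item[v.] (\cite{WZ12}) If $n=2$, a solution with a Stokes corner is not stable.
\item[vi.] (\cite{Pl92,BDT00,Sh12}) If $n=2$, Stokes and solitary waves of bounded Morse index, defined in conformal variables, stay away from the extreme wave.
\end{itemize}
\end{theorem}

To our knowledge, there was no dimension $n\ge3$ in which it was known whether a stable solution of \eqref{e:problem} can have a stagnation point. One obstacle is that no classification of blow-ups is available for $n\ge3$.

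\subsection{Main results}

We work with the variational solutions of Definition \ref{d:solution}, which assumes no regularity of the free boundary. This class contains classical solutions, the variational solutions of \cite{VW11} which satisfy the Bernstein bound $|\nabla u|^2\le y^+$, and limits of these. A solution is a pair $(u,\chi)$, and the reader may think of $\chi=\chi_{\{u>0\}}$. Stability and the Morse index refer to the second variation of the energy under vertical deformations only, which makes them weaker hypotheses than the usual ones. We write $\cS$ for the set of stagnation points.

\begin{theorem}\label{t:main}
Let $(u,\chi)$ be a solution of \eqref{e:problem} in $\Omega\subset\R^n$ which is stable, or has finite Morse index.
\begin{enumerate}
\item If $n\le5$, then $\cS=\emptyset$.
\item If $n=6$, then $\cS$ is locally finite.
\item If $n\ge7$, then $\dim_{\mathcal H}(\cS)\le n-6$.
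\end{enumerate}
\end{theorem}

Theorem \ref{t:main} covers all stagnation points, including those whose blow-ups vanish. It implies an a priori estimate, which is a local and higher-dimensional counterpart of Theorem \ref{t:previous}(vi).

\begin{corollary}\label{c:gap}(Distance from stagnation)
Let $n\le5$, and let $(u,\chi)$ be a solution in $B_2(0)$ with Morse index at most $m$ and $\int_{B_2(0)}|\nabla u|^2\le\Lambda$. There is a $\delta(n,m,\Lambda)>0$ such that $u=0$ in $B_1(0)\cap\{y<\delta\}$.
\end{corollary}

Both results are sharp. Let $U_n$ be the $\frac32$-homogeneous solution in $\R^n$ whose positivity set is a round cone about the $y$-axis (see Section \ref{ss:round}). Thus $U_2$ is the Stokes corner. With $r=|x|$ and a suitable $c>0$,
\begin{equation}\label{e:U6}
U_6=c\,\frac{(40y^3+60y^2r+12yr^2-7r^3)^+}{(r+y)^{3/2}}\qquad\text{in }\{y>0\}.
\end{equation}

\begin{theorem}\label{t:sharp}(Sharpness)
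The solution $U_6$ is stable. Moreover, in each ball $B_R(0)$ it is the unique minimizer of $J_{\sqrt{y^+}}$ among functions with the same boundary values which vanish outside the strictly larger cone $\{y>\frac6{25}|x|\}$. Consequently:
\begin{enumerate}
\item for every $n\ge6$ there is a stable solution in $\R^n$ for which $\cS$ is an $(n-6)$-plane;
\item in $B_1(0)\subset\R^6$, $U_6$ is a limit of stable solutions without stagnation points.
\end{enumerate}
\end{theorem}

\subsubsection{Minimizers}

Local minimizers are stable solutions near their stagnation points, so we obtain the following.

\begin{corollary}\label{c:minimizers}
Let $u$ be a local minimizer of $J_Q(\cdot,\Omega)$. Assume that either $Q=\sqrt{y^+}$, or $Q=\dist(\cdot,\Gamma)^{1/2}$ and $u=0$ in $\{y\le0\}$. Then $\partial\{u>0\}\cap\Gamma\cap\Omega$ is empty if $n\le5$, is locally finite if $n=6$, and has dimension at most $n-6$ if $n\ge7$.
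\end{corollary}

Thus, for $n\le5$, minimization cannot produce an interior stagnation point for any boundary data. Together with $k^*=7$, the corollary shows that the whole free boundary is smooth for $n\le5$, and that its singular set has dimension at most $n-6$. None of our proofs uses the value of $k^*$. In high dimensions, minimization does produce stagnation points.

\begin{theorem}\label{t:minimizer}
If $n\ge80$, then $U_n$ is an absolute minimizer of $J_Q$ in every ball, both for $Q=\sqrt{y^+}$ and for $Q=\dist(\cdot,\Gamma)^{1/2}$.
\end{theorem}

\begin{remark}
The dimension six is sharp for stable solutions. For minimizers, we prove only that the first dimension with a stagnation point lies between $6$ and $80$. Our results are specific to the gravitational exponent $\gamma=\frac12$.
\end{remark}

\subsection{Strategy and Organization}

The main step is to show that $\R^5$ contains no non-trivial stable cone. In the non-degenerate case, \cite{CJK04,JS15} prove instability by using second derivatives of $u$, as Simons did for minimal cones. We use first derivatives instead. We displace the cone vertically by $|x|^{-3/2}y^{-1/2}$, and use the Noether equations to remove all derivatives of $u$ from the second variation. A refinement of the Bernstein bound then removes $u$ itself. What is left is the integral of an explicit monotone function over the link of the cone, and the Faber--Krahn inequality determines its sign. The margin in $\R^5$ is small, so we give all constants explicitly. Every numerical inequality can be checked by hand.

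Section \ref{s:prelim} contains definitions. Sections \ref{s:density} and \ref{s:compact} prove the density bound and the compactness needed for blow-up arguments, following ideas of \cite{VW11,DPY26}. Section \ref{s:cones} treats cones in $\R^5$. Section \ref{s:proof} deduces Theorem \ref{t:main} and its corollaries. Section \ref{s:round} proves Theorems \ref{t:sharp} and \ref{t:minimizer} by a calibration, in the tradition of \cite{BDG69,DJ09}.

\section{Preliminaries}\label{s:prelim}

\subsection{Solutions and stability}

\begin{definition}\label{d:solution}
A \emph{solution} in an open set $\Omega$ is a pair $(u,\chi)$, with $u\ge0$ locally Lipschitz and $\chi:\Omega\to\{0,1\}$ measurable, which satisfies the following.
\begin{itemize}
\item[(a)] $u$ is harmonic in $\{u>0\}$, and $\chi_{\{u>0\}}\le\chi\le\chi_{\{y>0\}}$ a.e.
\item[(b)] (Noether equations) For all $\xi\in C^1_c(\Omega;\R^n)$,
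\[
\int(|\nabla u|^2+y\chi)\dv\xi-2\nabla u\cdot D\xi\,\nabla u+\chi\xi_n\,dx=0.
\]
\item[(c)] $(|\nabla u|^2-y^+)^+$ is subharmonic in $\Omega$ in the sense of distributions.
\end{itemize}
Its \emph{stagnation set} is $\cS:=\Omega\cap\Gamma\cap\spt(\chi\,dx)$.
\end{definition}

The set $\cS$ contains $\Omega\cap\Gamma\cap\partial\{u>0\}$, with equality if $\chi=\chi_{\{u>0\}}$. Since $|\nabla u|^2-y$ is subharmonic in $\{u>0\}$, condition (c) is a weak form of the inequality $|\nabla u|^2\le y$ on the free boundary. We shall use (b) also in the form
\begin{equation}\label{e:stress}
\nabla(y\chi)-\chi e_n=\dv T,\qquad T:=2\nabla u\otimes\nabla u-|\nabla u|^2\,\mathrm{Id}.
\end{equation}
Testing $\Delta u=0$ with $(u-\epsilon)^+\zeta$ and letting $\epsilon\to0$ gives
\begin{equation}\label{e:outer}
\int|\nabla u|^2\zeta\,dx=-\int u\nabla u\cdot\nabla\zeta\,dx\qquad\text{for }\zeta\in C_c^1(\Omega).
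\end{equation}

Let $\eta\in C_c^\infty(\Omega)$, and push $(u,\chi)$ forward by the map $x\mapsto x+\epsilon\eta e_n$. By a change of variables, the energy $\int|\nabla u|^2+y\chi$ becomes
\[
\int\big(|\nabla u|^2+(y+\epsilon\eta)\chi\big)(1+\epsilon\eta_y)-2\epsilon u_y\nabla u\cdot\nabla\eta+\epsilon^2\frac{u_y^2|\nabla\eta|^2}{1+\epsilon\eta_y}\,dx.
\]
The coefficient of $\epsilon$ vanishes by (b), and the coefficient of $\epsilon^2$ is
\begin{equation}\label{e:second}
I(\eta):=\int u_y^2|\nabla\eta|^2+\chi\eta\eta_y\,dx.
\end{equation}

\begin{definition}
A solution is \emph{stable} if $I\ge0$ on $C_c^\infty(\Omega)$. Its \emph{Morse index} is the supremum of the dimensions of the subspaces of $C_c^\infty(\Omega)$ on which $I$ is negative definite.
\end{definition}

For $x_0\in\Gamma$, these notions are invariant under the rescalings
\[
u_{x_0,r}(x):=r^{-3/2}u(x_0+rx),\qquad\chi_{x_0,r}(x):=\chi(x_0+rx).
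\]
A \emph{cone} is a solution in $\R^n$ which is fixed by all rescalings about the origin.

\begin{lemma}\label{l:growth}(Growth)
Let $(u,\chi)$ be a solution and $\Omega''\Subset\Omega'\Subset\Omega$. Then
\begin{equation}\label{e:growth}
|\nabla u|^2\le Ly\chi\quad\text{a.e. in }\Omega'',
\end{equation}
where $L$ depends only on $\Omega'$, $\Omega''$ and an upper bound for $\int_{\Omega'}|\nabla u|^2$.
\end{lemma}

\begin{proof}
The subharmonic function $w=(|\nabla u|^2-y^+)^+$ is locally bounded in terms of its $L^1$ norm. Its mollification at scale $\epsilon$ is subharmonic and vanishes in $\{y\le-\epsilon\}$. Comparison with a harmonic function in a half ball bounds the mollification by $C(y+\epsilon)^+$. Hence $w\le Cy^+$. Finally, $\nabla u=0$ a.e. in $\{\chi=0\}$.
\end{proof}

\begin{lemma}\label{l:index}
Let $x_0\in\Gamma\cap\Omega$. A solution in $\Omega$ which is stable in $\Omega\setminus\{x_0\}$ is stable in $\Omega$. A solution of finite Morse index is stable in some ball about $x_0$.
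\end{lemma}

\begin{proof}
By \eqref{e:growth}, cutting off $\eta$ in $B_\delta(x_0)$ changes $I(\eta)$ by $O(\delta^{n-1})$. This gives the first claim. If a solution were unstable in every punctured ball about $x_0$, there would be infinitely many $\eta$ with disjoint supports and $I(\eta)<0$. This gives the second.
\end{proof}

\subsection{Local minimizers}

A non-negative $u\in W^{1,2}(\Omega)$ is a \emph{local minimizer} if $J_Q(u,\Omega)\le J_Q(v,\Omega)$ whenever $u-v\in W_0^{1,2}(\Omega)$ and $\|\nabla(u-v)\|_{L^2}+\|\chi_{\{u>0\}}-\chi_{\{v>0\}}\|_{L^1}$ is sufficiently small. For H\"older continuous $Q\ge0$ we use the following facts from \cite[Sections 2, 3 and 6]{AC81}; see also \cite[Section 3]{Mc20}. A local minimizer is locally Lipschitz, subharmonic, and harmonic in $\{u>0\}$. Furthermore,
\begin{align}
\sup_{B_r(z)}u&\le C(n)\,r\max_{B_{2r}(z)}Q&&\text{if $u(z)=0$ and $r$ is small,}\label{e:AC1}\\
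\limsup_{\{u>0\}\ni x\to z}|\nabla u(x)|&\le Q(z)&&\text{if $z\in\partial\{u>0\}$ and $Q(z)>0$.}\label{e:AC2}
\end{align}
The smallness in \eqref{e:AC1} is locally uniform in $z$, and is not needed if $u$ is an absolute minimizer in $B_{2r}(z)$.

\begin{lemma}\label{l:minimizers}
Let $u$ be as in Corollary \ref{c:minimizers} and $x_0\in\Gamma\cap\partial\{u>0\}\cap\Omega$. Then $(u,\chi_{\{u>0\}})$ is a stable solution in a small ball $B$ about $x_0$.
\end{lemma}

\begin{proof}
If $Q=\sqrt{y^+}$, then $u$ is harmonic in $B\cap\{y<0\}$. By \eqref{e:AC1}, $u=O(|x-x_0|^{3/2})$, so Hopf's lemma forces $u=0$ in $B\cap\{y\le0\}$. Thus (a) holds for both weights. Each point of $\{u>0\}$ now lies within distance $y$ of $\{u=0\}$. After shrinking $B$, \eqref{e:AC1} and interior estimates give $|\nabla u|^2\le Cy^+$. By this and \eqref{e:AC2}, the function $(|\nabla u|^2-y^+)^+$, defined to be zero on $\{u=0\}$, is continuous. It is subharmonic where it is positive, which gives (c).

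Minimality gives (b) for $\xi$ supported in $\{y>0\}$. Cutting off a general $\xi$ in $\{y<\delta\}$ produces an error $O(\delta)$, so (b) holds. If $\eta\ge0$ and $\epsilon>0$, the map $x\mapsto x+\epsilon\eta e_n$ sends $\{y>0\}$ into itself, and minimality gives $I(\eta)\ge0$. By approximation this extends to non-negative Lipschitz $\eta$. Since $I(|\eta|)=I(\eta)$, the solution is stable.
\end{proof}

\subsection{Round cones}\label{ss:round}

On $\mathbb S^{n-1}$ we write $t=y/r$ and $s=\sqrt{1-t^2}$. The spherical gradient of $t$ has length $s$, and its Hessian is $-t$ times the metric. For a function $b(t)$ we therefore have, on the sphere,
\begin{equation}\label{e:zonal}
\dv(b\nabla t)=s^2b'-(n-1)tb,\qquad\Delta b=s^2b''-(n-1)tb'.
\end{equation}
Let $\mu=\frac32(n-\frac12)$ be the eigenvalue which corresponds to homogeneity $\frac32$. The solution of $\Delta F+\mu F=0$ which depends only on $t$ and is regular at $t=1$ is
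\[
F(t)={}_2F_1\Big(-\frac32,\,n-\frac12;\,\frac{n-1}2;\,\frac{1-t}2\Big).
\]
All coefficients of this series from the quadratic one onward are positive, so $F$ is convex. The functions $t$ and $nt^2-1$ have eigenvalues $n-1<\mu$ and $2n>\mu$. By Sturm comparison with them, $F$ has exactly one zero $t_0$ in $[0,1]$, and $0<t_0<n^{-1/2}$. In particular, $\mu$ is the first Dirichlet eigenvalue of the cap $\{t>t_0\}$. We set
\[
\hat U:=c\,r^{3/2}F(t),\qquad U_n:=\hat U\chi_{\{t>t_0\}},\qquad\text{where}\quad c^2(1-t_0^2)F'(t_0)^2=t_0,\quad c>0.
\]
Then $U_n$ solves \eqref{e:problem} classically away from the origin, and $(U_n,\chi_{\{t>t_0\}})$ is a cone.

\begin{lemma}\label{l:t0}
If $n=5$, then $t_0<0.27$.
\end{lemma}

\begin{proof}
For $t=0.27$ we have $\frac{1-t}2=0.365$. Keeping seven terms of the series and rounding down,
\[
F(0.27)>1-1.231875+0.20608+0.02037+0.00418+0.00108+0.00031>0.\qedhere
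\]
\end{proof}

\section{Density lower bounds}\label{s:density}

The exclusion of cusps in all dimensions by an isoperimetric argument is due to Du, Pu and Yang \cite{DPY26}. We need a version for pairs $(u,\chi)$, and include a short proof along the same lines.

\begin{lemma}\label{l:density}
Let $x_0\in\Gamma$, and let $(u,\chi)$ be a solution in $B_R(x_0)$ which satisfies \eqref{e:growth} there. Then for $0\le\zeta\in C_c^\infty(B_R(x_0))$,
\begin{equation}\label{e:BV}
\int\zeta\chi\,dx+\int|\nabla(\zeta y\chi)|\le C(n,L)\int y\chi|\nabla\zeta|\,dx.
\end{equation}
Moreover, there is an $\epsilon_0(n,L)>0$ such that $\int_{B_R(x_0)}y\chi\le\epsilon_0R^{n+1}$ implies $\chi=0$ a.e. in $B_{R/2}(x_0)$.
\end{lemma}

\begin{proof}
Taking $\xi=\zeta e_n$ in (b) bounds the first term of \eqref{e:BV}. For the second, let $\theta$ be smooth and non-decreasing, with $\theta=0$ on $[0,\epsilon]$ and $\theta=1$ on $[2\epsilon,\infty)$. In $\{u>0\}$ we have $\dv T=0$ and $T\nabla u=|\nabla u|^2\nabla u$. Hence, if $|\xi|\le\zeta$,
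\begin{align*}
\Big|\int\theta(u)\,T:D\xi\Big|&\le\sqrt L\int\theta'(u)|\nabla u|^2\sqrt y\,\zeta\\
&=-\sqrt L\int\theta(u)\nabla u\cdot\nabla(\sqrt y\,\zeta)\le L\int\chi\,(y|\nabla\zeta|+\zeta).
\end{align*}
Letting $\epsilon\to0$ and using \eqref{e:stress} proves \eqref{e:BV}.

Rescale so that $B_R(x_0)=B_1(0)$, and let $m(r)=\int_{B_r(0)}y\chi$. For $r<r'\le1$, \eqref{e:BV} and the Sobolev inequality bound both $\int_{B_r(0)}\chi$ and $\|y\chi\|_{L^{n/(n-1)}(B_r(0))}$ by $Cm(r')/(r'-r)$. By H\"older's inequality,
\[
m(r)\le C\Big(\frac{m(r')}{r'-r}\Big)^{1+1/n}.
\]
Iterating along $r_j=\frac12+2^{-j}$ gives $m(\frac12)=0$ if $m(1)$ is small enough.
\end{proof}

\section{Compactness and Blow-ups}\label{s:compact}

\begin{lemma}\label{l:compact}(Compactness)
Let $(u_j,\chi_j)$ be solutions in $\Omega$ with $u_j$ bounded in $W^{1,2}_{\loc}(\Omega)$. Along a subsequence, $u_j\to u$ locally uniformly and in $W^{1,2}_{\loc}$, and $\chi_j\to\chi$ in $L^1_{\loc}$, where $(u,\chi)$ is a solution. Furthermore:
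\begin{enumerate}
\item if each $(u_j,\chi_j)$ has Morse index at most $m$, then so does $(u,\chi)$;
\item if $x_j\in\spt(\chi_j\,dx)$ and $x_j\to x_0\in\Gamma\cap\Omega$, then $x_0$ is a stagnation point of $(u,\chi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{l:growth}, a subsequence of $u_j$ converges locally uniformly and weakly in $W^{1,2}_{\loc}$. The limit $u$ is harmonic in $\{u>0\}$. Thus \eqref{e:outer} holds for both $u_j$ and $u$, which makes the convergence strong. The bound \eqref{e:BV}, whose proof applies in any ball, gives compactness of $y\chi_j$, and hence of $\chi_j$, in $L^1_{\loc}$. Conditions (a)--(c) and the form $I$ now pass to the limit. This proves everything except (2). For (2), Lemma \ref{l:density} gives $\int_{B_R(x_0)}y\chi_j\ge\epsilon_0R^{n+1}$ for each small $R$ and all large $j$, and we let $j\to\infty$.
\end{proof}

For $x_0\in\Gamma$, the Weiss density is
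\[
W(r)=r^{-n-1}\int_{B_r(x_0)}|\nabla u|^2+y\chi\,dx-\frac32r^{-n-2}\int_{\partial B_r(x_0)}u^2\,d\sigma.
\]
By \cite[Theorem 3.5]{VW11}, whose proof uses only (b) and \eqref{e:outer},
\begin{equation}\label{e:weiss}
W(r_2)-W(r_1)=2\int_{r_1}^{r_2}r^{-n-1}\int_{\partial B_r(x_0)}\Big(\partial_\nu u-\frac{3u}{2r}\Big)^2d\sigma\,dr.
\end{equation}

\begin{lemma}\label{l:blowup}(Blow-ups)
Let $(u,\chi)$ be a stable solution, $x_0\in\cS$ and $r_j\to0$. A subsequence of $(u_{x_0,r_j},\chi_{x_0,r_j})$ converges to a stable cone $(u_0,\chi_0)$ with $\chi_0\not\equiv0$.
\end{lemma}

\begin{proof}
Lemmas \ref{l:growth} and \ref{l:compact} give a stable limit with $\chi_0\not\equiv0$. By \eqref{e:growth}, $W(0^+)$ is finite, so \eqref{e:weiss} shows that $u_0$ is $\frac32$-homogeneous. By \eqref{e:stress}, $\chi_0(\lambda\,\cdot)$ and $\chi_0$ then have the same gradient in $\{y>0\}$. Their difference there is an integer constant which depends continuously on $\lambda>0$, so it is zero.
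\end{proof}

The second inequality in the next lemma is the refinement of the Bernstein bound which we need in $\R^5$.

\begin{lemma}\label{l:bernstein}(Gradient bounds for cones)
Every cone satisfies
\[
|\nabla u|^2\le y\qquad\text{and}\qquad u_y+\frac u{8y}\le\sqrt y\qquad\text{in }\{u>0\}.
\]
\end{lemma}

\begin{proof}
Let $w=(|\nabla u|^2-y^+)^+$, and let $\lambda\ge0$ be the least constant such that $w\le\lambda y^+$ a.e. It is finite by Lemma \ref{l:growth} and homogeneity. The function $\lambda y-w$ is non-negative, superharmonic and $1$-homogeneous in $\{y>0\}$. If it were not zero, Hopf's lemma would bound it below by a positive multiple of $y$, contrary to the choice of $\lambda$. So $w=\lambda y^+$. If $\lambda>0$, then $\{u>0\}$ is non-empty and $|\nabla u|^2=(1+\lambda)y$ in it. Taking the Laplacian gives $D^2u=0$, which is incompatible with this equation. Hence $\lambda=0$. It follows that $u\le\frac23(y^+)^{3/2}$.

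Now let $g=u_y+\frac u{8y}-\sqrt y$. In $\{u>0\}$,
\[
\Delta g=\frac u{4y^3}+\frac{\sqrt y-u_y}{4y^2}\ge0,\qquad g\le\frac u{8y}\le\frac{\sqrt y}{12}.
\]
In particular, $\limsup g\le0$ at every point of $\partial\{u>0\}$. For $\epsilon>0$, the function $(g-\epsilon y)^+$, extended by zero, is therefore subharmonic in $\R^n$, bounded, and supported in a slab. The mean value inequality on large balls shows that it vanishes. Let $\epsilon\to0$.
\end{proof}

\section{Stable cones in dimension five}\label{s:cones}

\begin{theorem}\label{t:cones}
If $n\le5$ and $(u,\chi)$ is a stable cone in $\R^n$, then $\chi=0$ a.e.
\end{theorem}

Adding horizontal variables on which $(u,\chi)$ does not depend preserves the class of stable cones. We may therefore assume throughout this section that $n=5$, so that $\mu=\frac{27}4$. From now on in this section, $\nabla$, $\dv$ and $\Delta$ are the operators of $\mathbb S^4$, and unmarked integrals are over the hemisphere $\{t>0\}$. The symbol $u_y$ keeps its Euclidean meaning, so on the sphere
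\begin{equation}\label{e:uy}
u_y=q+\tfrac32tu,\qquad q:=\nabla u\cdot\nabla t.
\end{equation}
The proof is divided into four lemmata.

\begin{lemma}\label{l:stab}(Stability on the link)
We have $\int\chi t^{-2}<\infty$ and
\begin{equation}\label{e:stab}
\int Eu_y^2\ge-\int\chi\dv\Big(\frac2t\nabla t\Big),\qquad E:=t^{-3}+15t^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $h$ be smooth, and take $\eta=\zeta(\log r)\,r^{-2}h(t)$ in \eqref{e:second}. The terms containing $\zeta\zeta'$ integrate to zero, and $\|\zeta'\|_{L^2(\R)}/\|\zeta\|_{L^2(\R)}$ can be made arbitrarily small. Hence
\[
\int u_y^2\,(s^2h'^2+4h^2)\ge\int\chi\,(2th^2-s^2hh').
\]
Choose $h=(t+\delta)^{-1/2}$ for $t\ge0$. Since $u_y^2\le t\chi$, we obtain $\frac14\int\chi s^2(t+\delta)^{-2}\le4\int\chi$. Thus $\chi t^{-2}$ is integrable. Letting $\delta\to0$ by dominated convergence and multiplying by $4$ gives $\int Eu_y^2\ge\int\chi(2t^{-2}+6)$. By \eqref{e:zonal}, this is \eqref{e:stab}.
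\end{proof}

\begin{remark}\label{r:cutoff}
The next two lemmata integrate by parts with weights which are singular at $t=0$. Recall that $u\le t^{3/2}\chi$ and $|\nabla u|\le t^{1/2}\chi$. In each instance, cutting off the weight in $\{t<\delta\}$ produces an error of at most $C\int_{\{t<\delta\}}\chi t^{-2}$, which tends to zero.
\end{remark}

We define
\begin{gather*}
\ell:=\frac{219}{20}-\frac{15}2\log t,\qquad b:=\frac7{4t}-t\ell,\\
\beta:=-\dv(b\nabla t)=\frac7{4t^2}-\frac94+\frac{15}2t^2+(1-5t^2)\ell,\\
V:=3t^{-5}+\frac{21}2t^{-3}+\frac{15}8t^{-1}-\frac{123}8t+\frac{525}4t\log t.
\end{gather*}
The constant in $\ell$ is a constant of integration, chosen so that $V(1)=0$.

\begin{lemma}\label{l:noether}(Removing the gradient)
$\displaystyle\int\beta\chi\le\int Vu^2$.
\end{lemma}

\begin{proof}
Let $X$ be a tangent vector field on $\mathbb S^4$, and take $\xi=\zeta(r)\,rX$ in (b). Integrating in $r$, and using $\int_0^\infty r^6\zeta'\,dr=-6\int_0^\infty r^5\zeta\,dr$, we find
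\[
\int\big(|\nabla u|^2+\tfrac94u^2\big)\dv X-2\nabla X(\nabla u,\nabla u)+18\,uX\cdot\nabla u+\chi\dv(tX)=0.
\]
The third term integrates to $-9\int u^2\dv X$. Let $X=G(t)\nabla t$, so that $\nabla X(\nabla u,\nabla u)=G'q^2-tG|\nabla u|^2$. With $f:=\dv X+2tG=s^2G'-2tG$, the identity becomes
\[
\int f\big(|\nabla u|^2-\tfrac{27}4u^2\big)+\tfrac{27}2tGu^2-2G'q^2+\chi\dv(tG\nabla t)=0.
\]
By \eqref{e:outer} and homogeneity, $\frac12\Delta u^2=|\nabla u|^2-\frac{27}4u^2$ weakly on $\mathbb S^4$. Therefore
\begin{equation}\label{e:q}
\int-2G'q^2=-\int\chi\dv(tG\nabla t)-\int\big(\tfrac{27}2tG+\tfrac12\Delta f\big)u^2.
\end{equation}
Choose $G=\frac1{4t^2}+\ell$. Then $-2G'=E$, and
\[
f=-\tfrac12t^{-3}-\tfrac{15}2t^{-1}+\tfrac{15}2t-2t\ell,\qquad\Delta f=-6t^{-5}-15t^{-3}-105t+8t\ell.
\]
On the other hand, by \eqref{e:uy},
\[
\int E(u_y^2-q^2)=\int\big(\tfrac94t^2E-\tfrac32\dv(tE\nabla t)\big)u^2=\int\big(3t^{-3}+\tfrac{21}4t^{-1}+\tfrac{495}4t\big)u^2.
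\]
Adding this to \eqref{e:q} gives
\[
\int Eu_y^2=-\int\chi\dv(tG\nabla t)+\int Vu^2.
\]
Since $b=\frac2t-tG$, the lemma follows from \eqref{e:stab}.
\end{proof}

Next, we define
\[
K:=\frac45\,\frac{s^8}{t^2},\qquad\overline V:=\frac45s^8\Big(\frac{357}{64}t^{-5}+\frac{429}{16}t^{-3}+\frac{143}2t^{-1}\Big).
\]

\begin{lemma}\label{l:removeu}(Removing the function)
$\displaystyle\int\overline Vu^2\le\int K\chi$.
\end{lemma}

\begin{proof}
Let $Y=t^{-1/2}K$ and $M=(\frac{21}8t^{-2}+11)K$. Both are non-negative. We apply the second inequality of Lemma \ref{l:bernstein} twice, each time integrating by parts with \eqref{e:uy} and \eqref{e:zonal}:
\begin{align*}
\int K\chi&\ge\int Y\Big(u_y+\frac u{8t}\Big)=\int\Big(-s^2Y'+\frac{11}2tY+\frac Y{8t}\Big)u=\int\sqrt t\,Mu,\\
\int\sqrt t\,Mu&\ge\int Mu\Big(u_y+\frac u{8t}\Big)=\int\Big(-\frac12s^2M'+\frac72tM+\frac M{8t}\Big)u^2=\int\overline Vu^2.\qedhere
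\end{align*}
\end{proof}

\begin{lemma}\label{l:calculus}(Three elementary inequalities)
\begin{enumerate}
\item $V\le\overline V$ on $(0,1]$.
\item $\beta-K$ is decreasing on $(0,1]$.
\item $\int_{\{t>0.27\}}(\beta-K)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $z=t^2$.

(1) The function
\[
V/t=3z^{-3}+\tfrac{21}2z^{-2}+\tfrac{15}8z^{-1}-\tfrac{123}8+\tfrac{525}8\log z
\]
is convex in $\log z$. It vanishes at $z=1$, and at $z=\frac35$ it is less than $31-\frac{525}{16}<0$. Thus $V\le0\le\overline V$ for $z\ge\frac35$.

For $z\le\frac35$, put $\sigma=3z-1\in(-1,\frac45]$. Since $\log(1+\sigma)\le\sigma-\frac{\sigma^2}2+\frac{\sigma^3}3$ and $\log3+\frac{11}6>\frac{73}{25}$,
\[
-\log z\ge\tfrac{73}{25}-9z+\tfrac{27}2z^2-9z^3.
\]
Inserting this and expanding, we get
\begin{align*}
80\,t^5(\overline V-V)&\ge117-552z-296z^2+7124z^3-26301z^4+54287z^5-42674z^6\\
&=3^{-6}\big(3007+6381\sigma+\sigma^2P(\sigma)\big),
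\end{align*}
where
\[
P(\sigma)=121314+20642\sigma-62514\sigma^2-93183\sigma^3-42674\sigma^4.
\]
On $[-1,0]$ the last two terms of $P$ have non-negative sum, so $P\ge121314-20642-62514$. On $[0,\frac45]$ we have $P\ge121314-40009-47710-17480$. In both cases $P>16000$. Since $6381^2<4\cdot3007\cdot16000$, (1) follows.

(2) We compute
\[
\frac d{dz}(\beta-K)=-\frac1{z^2}\Big(\frac74-\frac45(1-z)^3(1+3z)\Big)-\frac{15}{4z}+\frac{105}4-5\ell.
\]
This is negative, because $(1-z)^3(1+3z)\le1$ and $\ell>10$.

(3) The measure of $\mathbb S^4$ projects to a multiple of $s^2\,dt$, and $\beta s^2=-(s^4b)'$. At $t=0.27$ we have $\log t>-1.31$, so that $b>0.872$, and also $s^4>0.859$. Hence $\int_{0.27}^1\beta s^2\,dt>0.749$. On the other hand,
\[
\int_{0.27}^1Ks^2\,dt=\frac45\Big[\frac1t+5t-\frac{10}3t^3+2t^5-\frac57t^7+\frac19t^9-\frac{256}{63}\Big]_{t=0.27}<\frac45\cdot0.928<0.743.\qedhere
\]
\end{proof}

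\begin{proof}[Proof of Theorem \ref{t:cones}]
If $u\equiv0$, then $\chi$ is constant in $\{y>0\}$ by \eqref{e:stress}. Since $\int\chi t^{-2}<\infty$, the constant is zero.

Suppose that $u\not\equiv0$, and let $\rho=\beta-K$. Lemmas \ref{l:noether}, \ref{l:removeu} and \ref{l:calculus}(1) give
\begin{equation}\label{e:rho}
\int\rho\chi\le0.
\end{equation}
Since $\int|\nabla u|^2=\frac{27}4\int u^2$, the first Dirichlet eigenvalue of $\{u>0\}\cap\mathbb S^4$ is at most that of the cap $\{t>t_0\}$. Caps minimize the first eigenvalue among subsets of the sphere of given measure \cite{Sp73}. So, by Lemma \ref{l:t0}, $\int\chi\ge\int\chi_*$, where $\chi_*$ is the indicator function of $\{t>0.27\}$.

Let $\rho_*=\rho(0.27)$. By Lemma \ref{l:calculus}(2) and (3), $\rho_*>0$ and $(\rho-\rho_*)(\chi-\chi_*)\ge0$. Therefore
\[
\int\rho\chi=\int\rho\chi_*+\int(\rho-\rho_*)(\chi-\chi_*)+\rho_*\int(\chi-\chi_*)>0.
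\]
This contradicts \eqref{e:rho}.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

By Lemma \ref{l:index}, we may assume that the solution is stable. Part (1) follows from Lemma \ref{l:blowup} and Theorem \ref{t:cones}.

For the other parts we use Federer's dimension reduction (see \cite[Appendix A]{Si83}), which rests on two observations. First, a blow-up of a cone at a stagnation point $x_1\ne0$ is invariant under translations along $x_1$, and it keeps the translation invariances of the cone. Second, suppose that a stable cone is invariant along an $(n-5)$-dimensional subspace of $\Gamma$. Using test functions with slowly varying cutoffs in the invariant directions, we see that its cross-section is a stable cone in $\R^5$. So $\chi\equiv0$ by Theorem \ref{t:cones}.

Let $n=6$, and suppose that points $x_j\in\cS\setminus\{x_0\}$ converge to $x_0\in\cS$. Blow up at $x_0$ with $r_j=|x_j-x_0|$. By Lemma \ref{l:compact}(2), the resulting cone has a stagnation point on the unit sphere. A second blow-up at that point has $\chi\not\equiv0$ and is invariant along a line, which is impossible. This proves (2).

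Let $n\ge7$, and suppose that $\mathcal H^d(\cS)>0$ for some $d>n-6$. Blow up at a point where $\cS$ has positive upper density for the content $\mathcal H^d_\infty$, along radii which realize this density. By Lemma \ref{l:compact}(2), the stagnation set of the resulting stable cone again has positive $\mathcal H^d$-measure. As long as the subspace of invariance of the cone has dimension less than $d$, we may repeat this at a point outside that subspace. We arrive at a stable cone with $\chi\not\equiv0$ which is invariant in at least $n-5$ directions. This contradiction proves (3).\qed

\begin{proof}[Proof of Corollaries \ref{c:gap} and \ref{c:minimizers}]
If Corollary \ref{c:gap} failed, there would be solutions satisfying its hypotheses, and points $x_j\in B_1(0)$ with $u_j(x_j)>0$ and $\dist(x_j,\Gamma)\to0$. The functions $u_j$ vanish in $\{y\le0\}$, so they are bounded in $W^{1,2}(B_2(0))$. By Lemma \ref{l:compact}, a limit has Morse index at most $m$ and has a stagnation point, contrary to Theorem \ref{t:main}. Corollary \ref{c:minimizers} follows from Lemma \ref{l:minimizers} and Theorem \ref{t:main}.
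\end{proof}

\section{Minimality of the round cone}\label{s:round}

In this section $n\ge6$, $U=U_n$, and $J=J_{\sqrt{y^+}}(\cdot,B_R(0))$. A \emph{competitor} is a non-negative $v\in W^{1,2}_{\loc}(\R^n)$ which equals $U$ outside $B_R(0)$. We use the identity
\begin{equation}\label{e:minmax}
J(\min\{v,U\})+J(\max\{v,U\})=J(v)+J(U),
\end{equation}
which holds for every non-negative $v\in W^{1,2}(B_R(0))$. Since $|\nabla(r+y)|^2=2(r+y)/r$ and $\Delta(r+y)=(n-1)/r$, the function
\[
\Phi:=(r+y)^{-k},\qquad k:=\tfrac{n-3}2,
\]
is harmonic in $\{y>0\}$. We calibrate with the family $\hat U+\lambda\Phi$, $\lambda\in\R$. Set
\[
A:=\Phi\nabla(\hat U/\Phi),\qquad D:=y-|A|^2.
\]
On $\{t=t_0\}$ we have $A=\nabla\hat U$, and hence $D=0$.

\begin{lemma}\label{l:calibration}(Calibration)
If $v$ is a competitor which vanishes in $\{y\le0\}$, then
\[
J(v)-J(U)=\int_{\{v>0\}}\Phi^2\Big|\nabla\frac{v-\hat U}\Phi\Big|^2dx+\int D\,(\chi_{\{v>0\}}-\chi_{\{U>0\}})\,dx.
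\]
\end{lemma}

\begin{proof}
Let $Z=\nabla\log\Phi$. Since $\Phi$ and $\hat U$ are harmonic, $\dv Z=-|Z|^2$ and $\dv A=-Z\cdot A$. Hence, a.e. in $\{y>0\}$,
\[
|\nabla v|^2+y\chi_{\{v>0\}}=\big(|\nabla v-vZ-A|^2+D\big)\chi_{\{v>0\}}+\dv(v^2Z+2vA).
\]
Here $\nabla v-vZ-A=\Phi\nabla\big((v-\hat U)/\Phi\big)$. Subtract the same identity for $U$ and integrate. The difference of the two vector fields has bounded support and zero trace on $\Gamma$. It lies in $W^{1,1}$ by Hardy's inequality, since $Z$ is homogeneous of degree $-1$. So its divergence integrates to zero.
\end{proof}

\subsection{Proof of Theorem \ref{t:sharp}}

For $n=6$, Euler's transformation of ${}_2F_1$ shows that $F$ is a positive multiple of $(1+t)^{-3/2}p(t)$, where
\[
p(t)=40t^3+60t^2+12t-7.
\]
This is \eqref{e:U6}. Since $p(\frac6{25})<0$, we have $t_0>\frac6{25}$. Now $\hat U/\Phi$ is a multiple of $r^3p(t)$, so $|A|^2$ is a multiple of $r(1+t)^{-3}(9p^2+s^2p'^2)$. Expanding, we find
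\[
D=y\Big(1-\frac{N(t)}{N(t_0)}\Big),\qquad N(t)=\frac{1600t^5+4240t^4+3760t^3+1208t^2+152t+65}{t(1+t)^3},
\]
and
\[
t^2(1+t)^4N'(t)=1600t^6+6400t^5+8960t^4+5104t^3+752t^2-260t-65.
\]
The coefficients of this polynomial change sign once, and its value at $\frac6{25}$ is positive. Thus $N$ is strictly increasing on $[\frac6{25},1]$. Writing $\mathcal C=\{t>\frac6{25}\}$, we conclude that $D<0$ in $\{U>0\}$ and $D>0$ in $\mathcal C\setminus\overline{\{U>0\}}$.

By Lemma \ref{l:calibration}, $J(v)\ge J(U)$ for every competitor which vanishes outside $\mathcal C$, with equality only if $v=U$. A small deformation with compact support in $\R^6\setminus\{0\}$ keeps $\{U>0\}$ inside $\mathcal C$. Hence the second variation is non-negative for all such deformations, vertical or not. By Lemma \ref{l:index}, $U$ is stable in $\R^6$. Adding $n-6$ horizontal variables proves (1).

For (2), let $R=1$ and $0<\delta<1$. Let $v_\delta$ minimize $J$ among non-negative functions which vanish outside $\mathcal C$ and equal $(1-\delta)U$ on $\partial B_1(0)$. Since $\min\{v_\delta,U\}$ is admissible for this problem, \eqref{e:minmax} and the uniqueness just proved give $v_\delta\le U$. As $v_\delta$ is subharmonic in $\mathcal C\cap B_1(0)$, the maximum principle in $\{U>0\}\cap B_1(0)$ improves this to
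\[
v_\delta\le(1-\delta)U.
\]
In particular, the constraint is inactive away from the origin. Estimate \eqref{e:AC1}, applied in balls of radius at most a small multiple of $r$, and the bound $v_\delta\le U$ give $|\nabla v_\delta|^2\le Cy^+$ near the origin. As in the proof of Lemma \ref{l:minimizers}, and by Lemma \ref{l:index}, $v_\delta$ is a stable solution in $B_1(0)$.

Its only possible stagnation point is the origin. Suppose that the origin is one, and let $(v_0,\chi_0)$ be a blow-up there. Then $v_0\le(1-\delta)U$, and $\chi_0\not\equiv0$ vanishes outside $\{t\ge t_0\}$. By \eqref{e:outer}, $v_0$ either vanishes or has Rayleigh quotient $\mu$ on the sphere. Hence $v_0=\lambda U$ with $0\le\lambda<1$. Now \eqref{e:stress} gives $\chi_0=\lambda^2\chi_{\{U>0\}}$, which is impossible. So $v_\delta$ has no stagnation points. Finally, $J(v_\delta)\le J((1-\delta)U)\le J(U)$, so $v_\delta\to U$ as $\delta\to0$ by lower semicontinuity and uniqueness.\qed

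\subsection{Proof of Theorem \ref{t:minimizer}}

We first bound $t_0$ from below.

\begin{lemma}\label{l:t0lower}
We have $t_0>\frac1{2\sqrt n}$. In particular, $kt_0(1-t_0)\ge2$ if $n\ge80$.
\end{lemma}

\begin{proof}
Suppose that $t_0\le\frac1{2\sqrt n}$. In this proof we integrate over the cap $\{t>t_0\}\subset\mathbb S^{n-1}$. The function $f=t^{3/2}-t_0^{3/2}$ satisfies $(\Delta+\mu)f=\frac34t^{-1/2}-\mu t_0^{3/2}$. Since $\mu$ is the first eigenvalue of the cap, $\int f(\Delta+\mu)f\le0$. That is,
\begin{equation}\label{e:rayleigh}
\mu t_0^{3/2}\int f\ge\frac34\int t^{-1/2}f.
\end{equation}
The mean of $t$ over the cap is at least its mean over the hemisphere, which is at least $(\frac2{\pi n})^{1/2}$. So the mean of $t^{3/2}$ over the cap is at least $(\frac2{\pi n})^{3/4}\ge2t_0^{3/2}$, and $\int t^{3/2}\le2\int f$. Using $\dv(t\nabla t)=1-nt^2$, we get
\[
\int(nt^2-1)f=\frac32\int s^2t^{3/2}\le3\int f.
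\]
Thus $\int t^2f\le\frac4n\int f$, and Jensen's inequality gives $\int t^{-1/2}f\ge(\frac n4)^{1/4}\int f$. Since $\mu<\frac32n$, \eqref{e:rayleigh} yields $t_0^{3/2}>(2\sqrt n)^{-3/2}$, a contradiction. For the last claim, $t_0<\frac12$, and $\frac{n-3}{4\sqrt n}(1-\frac1{2\sqrt n})>2$ when $n\ge80$.
\end{proof}

Let $n\ge80$. It suffices to treat $Q=\sqrt{y^+}$, because passing to $Q=|y|^{1/2}$ does not change the energy of $U$ and does not lower that of any competitor. By \eqref{e:minmax}, we may consider the cases $v\le U$ and $v\ge U$ separately.

\emph{Case 1: $v\le U$.} By Lemma \ref{l:calibration}, it is enough to show that $D\le0$ for $t\ge t_0$. Let $d=t-t_0\ge0$. By convexity, $F'(t)\ge F'(t_0)>0$ and $F(t)\ge F'(t_0)d$. So, at $r=1$,
\begin{align*}
|A|^2&=c^2\Big[s^2\Big(F'+\frac{kF}{1+t}\Big)^2+\frac{n^2}4F^2\Big]\ge\frac{t_0}{1-t_0^2}\Big[s^2+2kd(1-t)+\frac{n^2}4d^2\Big]\\
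&=t_0+\frac{2kt_0(1-t_0)-2t_0^2}{1-t_0^2}\,d+\frac{t_0}{1-t_0^2}\Big(\frac{n^2}4-n+2\Big)d^2.
\end{align*}
By Lemma \ref{l:t0lower}, this is at least $t_0+d=t$, as required.

\emph{Case 2: $v\ge U$.} Let $\psi=v-U$. Integrating by parts,
\[
J(v)-J(U)=\int|\nabla\psi|^2dx-2\int_{\partial\{U>0\}}\sqrt y\,\psi\,d\sigma+\int_{\{0<t<t_0\}}y\chi_{\{\psi>0\}}\,dx.
\]
Write $t=\sin\phi$, $t_0=\sin\phi_0$, $w=\cos^{n-2}\phi$ and $w_0=w(\phi_0)$. We discard the Dirichlet energy in $\{y<0\}$, keep only the derivatives in $r$ and $\phi$, and apply Hardy's inequality along each ray. It then suffices to show that on a.e. meridian of a.e. sphere, the function $\Psi(\phi)=r^{-3/2}\psi$ satisfies
\begin{equation}\label{e:meridian}
\int_0^{\pi/2}\Big(\Psi'^2+\frac{(n-2)^2}4\Psi^2\Big)w\,d\phi-2\sqrt{t_0}\,w_0a+\int_0^{\phi_0}\chi_{\{\Psi>0\}}\,w\sin\phi\,d\phi\ge0,
\end{equation}
where $a=\Psi(\phi_0)$. We may assume that $a>0$.

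The function $h=(1+\sin\phi)^{-k}$ solves $(wh')'=k(n-2-k)wh$, and $k(n-2-k)\le\frac{(n-2)^2}4$. Expanding $\int_{\phi_0}^{\pi/2}(\Psi'-\Psi h'/h)^2w\,d\phi\ge0$ gives
\[
\int_{\phi_0}^{\pi/2}\Big(\Psi'^2+\frac{(n-2)^2}4\Psi^2\Big)w\,d\phi\ge\kappa w_0a^2,\qquad\kappa:=\frac{k\cos\phi_0}{1+t_0}\ge k(1-t_0).
\]
By Lemma \ref{l:t0lower}, $\kappa\phi_0\ge2$.

Let $(\phi_0-\delta,\phi_0)$ be the largest interval of this form in $(0,\phi_0)$ on which $\Psi>0$. On it, $w\ge w_0$ and $\sin\phi\ge t_0\phi/\phi_0$. So the last integral in \eqref{e:meridian} is at least $w_0t_0\delta(1-\frac\delta{2\phi_0})$. If $\delta=\phi_0$, the left side of \eqref{e:meridian}, divided by $w_0$, is at least
\[
\kappa a^2-2\sqrt{t_0}\,a+\frac{t_0\phi_0}2\ge t_0\Big(\frac{\phi_0}2-\frac1\kappa\Big)\ge0.
\]
If $\delta<\phi_0$, then $\Psi(\phi_0-\delta)=0$, and the same quantity is at least
\[
\Big(\kappa+\frac1\delta\Big)a^2-2\sqrt{t_0}\,a+t_0\delta\Big(1-\frac\delta{2\phi_0}\Big)\ge t_0\delta\Big(1-\frac\delta{2\phi_0}-\frac1{1+2\delta/\phi_0}\Big)\ge0.
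\]
This proves \eqref{e:meridian}, and with it Theorem \ref{t:minimizer}.\qed

\begin{thebibliography}{BDG69}

\bibitem[AC81]{AC81} H. W. Alt and L. A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981).

\bibitem[AFT82]{AFT82} C. J. Amick, L. E. Fraenkel, and J. F. Toland, \emph{On the Stokes conjecture for the wave of extreme form}, Acta Math. 148 (1982).

\bibitem[AL12]{AL12} D. Arama and G. Leoni, \emph{On a variational approach for water waves}, Comm. Partial Differential Equations 37 (2012).

\bibitem[BDG69]{BDG69} E. Bombieri, E. De Giorgi, and E. Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. 7 (1969).

\bibitem[BDT00]{BDT00} B. Buffoni, E. N. Dancer, and J. F. Toland, \emph{The sub-harmonic bifurcation of Stokes waves}, Arch. Ration. Mech. Anal. 152 (2000).

\bibitem[CJK04]{CJK04} L. A. Caffarelli, D. Jerison, and C. E. Kenig, \emph{Global energy minimizers for free boundary problems and full regularity in three dimensions}, Contemp. Math. 350 (2004).

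\bibitem[DJ09]{DJ09} D. De Silva and D. Jerison, \emph{A singular energy minimizing free boundary}, J. Reine Angew. Math. 635 (2009).

\bibitem[DPY26]{DPY26} L. Du, Y. Pu, and C. Yang, \emph{Nonexistence of cusp singularities for gravity waves of extreme form}, arXiv:2611.11776.

\bibitem[GL18]{GL18} G. Gravina and G. Leoni, \emph{On the existence of non-flat profiles for a Bernoulli free boundary problem}, arXiv:1805.00601.

\bibitem[JS15]{JS15} D. Jerison and O. Savin, \emph{Some remarks on stability of cones for the one-phase free boundary problem}, Geom. Funct. Anal. 25 (2015).

\bibitem[Mc20]{Mc20} S. McCurdy, \emph{One-phase free-boundary problems with degeneracy}, arXiv preprint, 2020.

\bibitem[Mc21]{Mc21} S. McCurdy, \emph{Conditions for eliminating cusps in one-phase free boundary problems with degeneracy}, arXiv:2111.03150.

\bibitem[MN22]{MN22} S. McCurdy and L. Naples, \emph{Non-existence of cusps for degenerate Alt--Caffarelli functionals}, arXiv preprint, 2022.

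\bibitem[OAI26]{OAI26} OpenAI, \emph{The critical dimension for one-phase Bernoulli minimizers}, preprint, 2026, github.com/openai/math.

\bibitem[Pl92]{Pl92} P. I. Plotnikov, \emph{Nonuniqueness of solutions of the problem of solitary waves and bifurcation of critical points of smooth functionals}, Math. USSR Izv. 38 (1992).

\bibitem[Pl02]{Pl02} P. I. Plotnikov, \emph{Proof of the Stokes conjecture in the theory of surface waves}, Stud. Appl. Math. 108 (2002); Russian original 1982.

\bibitem[Sh12]{Sh12} E. Shargorodsky, \emph{An estimate for the Morse index of a Stokes wave}, arXiv:1203.5811.

\bibitem[Si83]{Si83} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem[Sp73]{Sp73} E. Sperner, Jr., \emph{Zur Symmetrisierung von Funktionen auf Sph\"aren}, Math. Z. 134 (1973).

\bibitem[VW11]{VW11} E. V\u{a}rv\u{a}ruc\u{a} and G. S. Weiss, \emph{A geometric approach to generalized Stokes conjectures}, Acta Math. 206 (2011).

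\bibitem[WZ12]{WZ12} G. S. Weiss and G. Zhang, \emph{The second variation of the stream function energy of water waves with vorticity}, J. Differential Equations 253 (2012).

\end{thebibliography}

\end{document}
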